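\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title[Intersection Multiplicities and Lengths]
{Intersection Multiplicities of Integral Subschemes
Are Not Bounded by Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Mathematics Subject Classification} 2020.
Primary: 13H15; Secondary: 13D22, 13H05, 14C17.}
\keywords{intersection multiplicity, regular local rings, mixed
characteristic, reduction to the diagonal.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\mf}{\mathfrak}
\newcommand{\bs}{\boldsymbol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tor}{\opn{Tor}}
\newcommand{\hgt}{\opn{ht}}
\newcommand{\pd}{\opn{pd}}

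\begin{document}

\begin{abstract}
When two subvarieties of a smooth variety meet properly at a point,
their intersection multiplicity is at most the length of their
intersection. We show that on regular schemes of mixed
characteristic there is no such bound, even up to a constant factor.
For every prime $p$, every positive rational number is the ratio of
multiplicity to length for some pair of integral subschemes, both
flat over $\Z$, that meet properly at a point of residue
characteristic $p$. We also prove that the classical inequality does
hold on schemes that are smooth over a regular base of dimension at
most three.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Serre \cite{Se} defined the intersection multiplicity of two finitely
generated modules $M, N$ over a regular local ring $R$, whose tensor
product has finite length, to be
\[ \chi^R(M,N) := \sum_{i \geq 0} (-1)^i \,
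\ell \bigl( \Tor^R_i(M,N) \bigr) . \]
Here $\ell$ denotes length. The geometric case is that of two prime
ideals $\mf p, \mf q \subset R$ that {\em meet properly}. By this we
mean that $R/(\mf p + \mf q)$ has finite length and
$\dim R/\mf p + \dim R/\mf q = \dim R$.

On a smooth variety the higher Tor modules correct an overcount. One
has
\begin{equation} \label{eq.classical}
\chi^R(R/\mf p, R/\mf q) \leq \ell \bigl( R/(\mf p + \mf q) \bigr) ,
\end{equation}
with equality exactly when $R/\mf p$ and $R/\mf q$ are
Cohen--Macaulay; see \cite[Section 8.2]{Fu} and \cite[Chapter V]{Se}.
The question of whether (\ref{eq.classical}) is true in every regular
local ring goes back to Serre. It is the most basic case of his
conjecture that the partial Euler characteristics
$\sum_{i \geq j} (-1)^{i-j} \ell(\Tor^R_i(M,N))$ are nonnegative.

Lichtenbaum \cite{Li} and Hochster \cite{Ho} proved that conjecture
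for unramified regular local rings. For arbitrary regular local
rings, Roberts \cite{Ro} and Gillet--Soul\'e \cite{GS} proved that
$\chi^R$ vanishes when the dimensions are too small, and Gabber
proved that it is nonnegative (see \cite{Be}). Neither theorem bounds
the multiplicity of a proper intersection from above. Over singular
rings, modules of finite projective dimension are known to behave
badly: see Dutta--Hochster--McLaughlin \cite{DHM} for negative
multiplicities, Dutta \cite{Du} for negative partial Euler
characteristics, and Ma \cite{Ma} for the conjectures of Peskine and
Szpiro.

We answer the question for prime ideals, and determine all possible
values of the ratio between the two sides of (\ref{eq.classical}).

\begin{thm} \label{thm.main}
Let $p$ be a prime number and let $\rho$ be a positive rational
number. There is a regular local ring $R$, essentially of finite type
over $\Z$ and with residue field $\F_p$, and there are prime ideals
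$\mf p, \mf q \subset R$ that meet properly, such that:
\begin{enumerate}
\item $\chi^R(R/\mf p, R/\mf q) =
\rho \cdot \ell \bigl( R/(\mf p + \mf q) \bigr)$.
\item Neither $\mf p$ nor $\mf q$ contains $p$.
\item The ring $R/\mf q$ is not Cohen--Macaulay.
\end{enumerate}
\end{thm}

The proof is completed in Section \ref{sec.integral}. Taking $\rho$
large, we see that (\ref{eq.classical}) cannot be repaired by a
constant factor, even one that depends on $p$. Taking $\rho = 1$, we
see that the criterion for equality fails too.

Integrality is a real constraint here. Along a prime filtration of a
module the multiplicity is additive, whereas the length of a tensor
product is only subadditive. So a pair of modules with
$\chi^R(M,N) > \ell(M \otimes_R N)$ does not formally yield a pair
of prime ideals with the same property.

Our second result says that a small amount of ramification does no
harm.

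\begin{thm} \label{thm.small}
Let $A$ be a regular local ring of dimension at most $3$, and let $R$
be a localization at a prime of a smooth $A$-algebra. Then
\textup{(\ref{eq.classical})} holds for all prime ideals
$\mf p, \mf q \subset R$ that meet properly.
\end{thm}

This covers strictly semistable schemes of any dimension, at points
where at most three components of the special fiber meet. It is
proved in Section \ref{sec.diagonal}, using Serre's reduction to the
diagonal relative to $A$. Skalit \cite{Sk} worked in a similar
relative setting, over a base of dimension two, to prove positivity
of $\chi^R$.

We now outline the proof of Theorem \ref{thm.main}. We work in a
regular local ring where $p = \sum_i q_i u_i$, the $u_i$ being
coordinates. Modulo $p$ this is the equation of a quadric cone, the
kind of singularity that is used in \cite{DHM}. We write down an
ideal $J$ such that, thanks to this equation, the generators of $J$
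other than $p$ contribute very little to the relevant length. In
equal characteristic the generator corresponding to $p$ would
contribute at least the whole multiplicity. In mixed characteristic
we can make its contribution small too, by taking $q_1, \ldots, q_n$
to be quadratic forms and using the identity
\[ (w_1 + \cdots + w_N)^p = w_1^p + \cdots + w_N^p + p \, \delta . \]
Finally we pass from ideals to integral subschemes, by means of two
affine blowups and a finite cover.

The polynomial $\delta$ is the one that describes addition of Witt
vectors of length two. Its nonvanishing on the Frobenius neighborhood
of the vertex of a quadric is the mechanism behind Koblitz's example
in \cite[Section 3]{BO}, and behind the nonliftable schemes of
Zdanowicz \cite{Zd}. We need a quantitative form of it. For this we
use the principle, familiar in modular representation theory, that
high tensor powers of a module with a free summand are almost free
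(cf.\ \cite{BS}).

\tableofcontents

\section{Review of Multiplicities} \label{sec.review}

All rings are commutative and noetherian, and all modules are
finitely generated.

Let $\bs s = (s_1, \ldots, s_k)$ be a sequence in the maximal ideal
of a local ring $S$, with Koszul complex $K(\bs s)$. If $M$ is an
$S$-module such that $M / \bs s M$ has finite length, we write
\[ e(\bs s; M) := \sum_i (-1)^i \,
\ell \bigl( \opn{H}_i (K(\bs s) \otimes_S M) \bigr) . \]
If $S$ is regular and $\bs s$ is a regular sequence, then
$e(\bs s; M) = \chi^S \bigl( M, S/(\bs s) \bigr)$.

\begin{thm}[{\cite{AB}, \cite[Chapters IV and V]{Se}}]
\label{thm.koszul}
In this situation $\dim M \leq k$, and:
\begin{enumerate}
\item $0 \leq e(\bs s; M) \leq \ell(M / \bs s M)$.
\item $e(\bs s; M) =
\sum_{\mf r} \ell(M_{\mf r}) \, e(\bs s; S/\mf r)$, where $\mf r$
runs over the primes in the support of $M$ with
$\dim S/\mf r = k$.
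\end{enumerate}
\end{thm}

Suppose $C$ is a bounded complex of $S$-modules, and each
$\opn{H}_i(C) / \bs s \opn{H}_i(C)$ has finite length. Filtering $C$
by its truncations gives
\begin{equation} \label{eq.euler}
\sum_i (-1)^i \, \ell \bigl( \opn{H}_i(K(\bs s) \otimes_S C) \bigr)
= \sum_i (-1)^i \, e \bigl( \bs s; \opn{H}_i(C) \bigr) .
\end{equation}

\begin{thm} \label{thm.known}
Let $S$ be a regular local ring, and let $M, N$ be nonzero
$S$-modules such that $M \otimes_S N$ has finite length.
\begin{enumerate}
\item \textup{(\cite{Ro}, \cite{GS})}
If $\dim M + \dim N < \dim S$, then $\chi^S(M,N) = 0$.
\item \textup{(\cite[Chapter V]{Se})}
The largest $i$ such that $\Tor^S_i(M,N) \neq 0$ is
\[ \pd_S M + \pd_S N - \dim S . \]
\end{enumerate}
\end{thm}

\section{Quadratic Forms and Witt Addition} \label{sec.witt}

Fix a prime $p$ and a power $m \geq p$ of $p$. Put $m' := m/p$. For
$N \geq 1$ consider the following elements of
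$\Z[x_1, y_1, \ldots, x_N, y_N]$:
\begin{equation} \label{eq.witt}
q := \sum_j x_j y_j , \quad
w_j := (x_j y_j)^{m'} , \quad
h := \sum_j w_j , \quad
\delta := \frac{1}{p} \Bigl( h^p - \sum_j w_j^p \Bigr) .
\end{equation}
Then $h \equiv q^{m'}$ modulo $p$, and $\delta$ is a homogeneous
polynomial of degree $p$ in the $w_j$, with integer coefficients.
Let
\[ Z_N := \F_p[x_1, y_1, \ldots, x_N, y_N] \, / \,
(x_1^m, y_1^m, \ldots, x_N^m, y_N^m) . \]
This algebra has length $m^{2N}$. In it $q^m = 0$ and $\delta^p = 0$.
So $Z_N$ is a module over the artinian Gorenstein local algebra
\[ H := \F_p[q, \delta] / (q^m, \delta^p) , \]
where now $q$ and $\delta$ are regarded as variables.

\begin{prop} \label{prop.witt}
There is an integer $N$ such that
\[ \ell \bigl( Z_N / (q) \bigr) \leq \tfrac{5}{4} \, m^{2N-1}
\quad \text{and} \quad
\ell \bigl( Z_N / (q, \delta) \bigr) \leq \tfrac{3}{4} \, m^{2N-1} .
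\]
\end{prop}

Two lemmas prepare for the proof.

\begin{lem} \label{lem.summand}
For $N_0 := p^2 - 1$ the $H$-module $Z_{N_0}$ has a direct summand
isomorphic to $H$.
\end{lem}

\begin{proof}
In the torsion-free ring
$\Z[w_1, \ldots, w_{N_0}] / (w_1^2, \ldots, w_{N_0}^2)$ we have
$p \delta = h^p$, and therefore
\[ p^{p-1} \, h^{p-1} \delta^{p-1} = h^{p^2-1}
= (p^2-1)! \; w_1 \cdots w_{N_0} . \]
The exponent of $p$ in $(p^2-1)!$ is $p-1$. Hence the coefficient of
$w_1 \cdots w_{N_0}$ in the polynomial $h^{p-1} \delta^{p-1}$ is
prime to $p$.

Modulo $p$ we have
$q^{m-1} \delta^{p-1} = q^{m'-1} \cdot h^{p-1} \delta^{p-1}$.
In every monomial of the first factor all exponents are less than
$m'$. In every monomial of the second factor all exponents are
divisible by $m'$. So there is no cancellation in the product, and
the monomial $(x_1 y_1)^{m'-1} w_1 \cdots w_{N_0}$ occurs in it with
a nonzero coefficient. The exponents of this monomial are at most
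$2m' - 1 < m$. Thus $q^{m-1} \delta^{p-1} \neq 0$ in $Z_{N_0}$.

The element $q^{m-1} \delta^{p-1}$ spans the socle of $H$, so
$H \to Z_{N_0}$ is injective. It splits because $H$ is
self-injective.
\end{proof}

Let $\gamma(s,t) := \bigl( (s+t)^p - s^p - t^p \bigr) / p$. This is a
symmetric integer polynomial, divisible by $st$. Given $H$-modules
$M'$ and $M''$, denote by $q', \delta'$ and $q'', \delta''$ the
operators on $M' \otimes_{\F_p} M''$ coming from the two factors.
The commuting operators
\[ q := q' + q'' , \qquad
\delta := \delta' + \delta'' +
\gamma \bigl( (q')^{m'}, (q'')^{m'} \bigr) \]
satisfy $q^m = \delta^p = 0$. They define an $H$-module, which we
denote by $M' \odot M''$. This operation is symmetric, and it is
exact in each argument. By (\ref{eq.witt}) we have
$Z_{N' + N''} \cong Z_{N'} \odot Z_{N''}$.

\begin{lem} \label{lem.free}
If $M'$ is a free $H$-module, then so is $M' \odot M''$.
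\end{lem}

\begin{proof}
We have $M' \odot \F_p \cong M'$, since $\gamma(s,0) = 0$. So a
composition series of $M''$ gives a filtration of $M' \odot M''$
with free quotients.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop.witt}}]
By Lemma \ref{lem.summand} we can write $Z_{N_0} \cong H \oplus G_1$,
and then $\ell(G_1) < m^{2N_0}$. By Lemma \ref{lem.free} and
induction on $k$, there are decompositions
$Z_{k N_0} \cong F_k \oplus G_k$ with $F_k$ free and
$\ell(G_k) = \ell(G_1)^k$. Take $N := k N_0$, with $k$ so large that
$\ell(G_k) \leq \frac{1}{4} m^{2N-1}$. It remains to note that
\[ \ell(F_k / q F_k) = \frac{\ell(F_k)}{m} \leq m^{2N-1} , \qquad
\ell \bigl( F_k / (q, \delta) F_k \bigr) = \frac{\ell(F_k)}{mp}
\leq \tfrac{1}{2} \, m^{2N-1} . \qedhere \]
\end{proof}

\section{The Length Estimate} \label{sec.estimate}

In this section and the next one we fix a prime $p$ and a real number
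$\epsilon > 0$. We choose positive integers $n, d, m, N$, in this
order, as follows.
\begin{enumerate}
\item[(i)] $(3/4)^n < \epsilon / 2$.
\item[(ii)] $(n+1) (5/4)^n / d < \epsilon / 2$.
\item[(iii)] $m$ is a power of $p$, and $m' = m/p \geq nd$.
\item[(iv)] $N$ is as in Proposition \ref{prop.witt}, for this $m$.
\end{enumerate}
Put
\[ E := d^{n+1} \, m^{n(2N-1)} . \]
This number will turn out to be an intersection multiplicity.

Take variables $x_{ij}, y_{ij}$ for $1 \leq i \leq n$ and
$1 \leq j \leq N$, and further variables $q_0, u_0, \ldots, u_n$.
For $1 \leq i \leq n$ let $q_i, h_i, \delta_i$ be the polynomials
(\ref{eq.witt}) in the variables
$x_{i1}, y_{i1}, \ldots, x_{iN}, y_{iN}$. Define
\[ A := \Z[\bs x, \bs y, q_0, \bs u]_{(p, \bs x, \bs y, q_0, \bs u)}
\, \Big/ \, \Bigl( p - \sum_{i=0}^n q_i u_i \Bigr) . \]
This is a regular local ring of characteristic $0$, with residue
field $\F_p$. The variables form a regular system of parameters, and
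$\dim A = 2nN + n + 2$.

\begin{dfn} \label{dfn.ideals}
\begin{enumerate}
\item Let $I \subset A$ be the ideal generated by all the $x_{ij}^m$
and by $q_0, \ldots, q_n$. Note that $p \in I$.
\item Let $\bs f = (f_1, \ldots, f_c)$ be the sequence consisting of
all the $y_{ij}^m$ and of $u_0^d, \ldots, u_n^d$. Thus
$c = nN + n + 1$.
\item For $0 \leq i \leq n$, and for a multi-index
$\alpha = (\alpha_0, \ldots, \alpha_n)$ with $\alpha_i = 0$ and
$|\alpha| \leq nd$, let
\[ \omega_{i, \alpha} := q_i^{\, nd - |\alpha|} \, \bs u^{\alpha} . \]
Let $J \subset A$ be the ideal generated by $\bs f$, by $p$, and by
all the $\omega_{i, \alpha}$.
\end{enumerate}
\end{dfn}

\begin{prop} \label{prop.estimate}
The $A$-module $L := J / \bigl( IJ + (\bs f) \bigr)$ has length less
than $\epsilon E$.
\end{prop}

\begin{proof}
The module $L$ is annihilated by $I + (\bs f)$, and
\begin{equation} \label{eq.artin}
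A / \bigl( I + (\bs f) \bigr) \cong
\bigl( Z_N / (q) \bigr)^{\otimes n} \otimes_{\F_p}
\F_p[\bs u] / (u_0^d, \ldots, u_n^d) .
\end{equation}
Let $L_0 \subset L$ be the submodule generated by the class of $p$.
We estimate the lengths of $L_0$ and $L / L_0$ separately.

Take $1 \leq i \leq n$. Since $m' \geq nd$, the element $q_i^{m'}$ is
a multiple of $\omega_{i,0}$, and so it lies in $I \cap J$. Also
$p \in I \cap J$, and $h_i \equiv q_i^{m'}$ modulo $p$. Hence
$h_i \in I \cap J$ and $h_i^p \in IJ$. It follows that
\begin{equation} \label{eq.key}
\delta_i \cdot p = h_i^p - \sum_j x_{ij}^m y_{ij}^m
\ \in \ IJ + (\bs f) .
\end{equation}
So the cyclic module $L_0$ is annihilated by
$\delta_1, \ldots, \delta_n$. By (\ref{eq.artin}) and Proposition
\ref{prop.witt},
\[ \ell(L_0) \leq d^{n+1} \, \ell \bigl( Z_N / (q, \delta) \bigr)^n
\leq (3/4)^n E < \epsilon E / 2 . \]

If some $\alpha_j \geq d$ then $\omega_{i, \alpha} \in (\bs f)$. So
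$L / L_0$ is generated by the $(n+1) d^n$ elements
$\omega_{i, \alpha}$ in which all $\alpha_j < d$. For such an element
$|\alpha| \leq nd - 1$. Let $e_j$ denote the $j$-th unit
multi-index. For $j \neq i$ we have
\[ u_j \, \omega_{i, \alpha} = q_i \, \omega_{i, \alpha + e_j}
\in IJ . \]
From $q_i u_i = p - \sum_{j \neq i} q_j u_j$ we get
\[ u_i \, \omega_{i, \alpha} =
p \, q_i^{\, nd - |\alpha| - 1} \bs u^{\alpha}
- \sum_{j \neq i} q_j \, \omega_{i, \alpha + e_j}
\ \in \ (p) + IJ . \]
Thus $L / L_0$ is annihilated by $u_0, \ldots, u_n$. Using
(\ref{eq.artin}) and Proposition \ref{prop.witt} once more,
\[ \ell(L / L_0) \leq (n+1) d^n \, \ell \bigl( Z_N / (q) \bigr)^n
\leq \frac{n+1}{d} \, (5/4)^n E < \epsilon E / 2 . \qedhere \]
\end{proof}

\section{Construction of the Integral Subschemes}
\label{sec.integral}

We keep the notation of Section \ref{sec.estimate}. Let
$\bs z = (z_1, \ldots, z_b)$ be the sequence consisting of the
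$x_{ij}^m$ with $j \geq 2$, and of $q_0, \ldots, q_n$. Thus
$b = nN + 1$ and $b + c = \dim A$. Put
\[ \nu := \prod_{i=1}^n y_{i1}^m , \qquad
\omega := \omega_{0,0} = q_0^{\, nd} \in J . \]
Take new variables $\bs s = (s_1, \ldots, s_b)$ and
$\bs t = (t_1, \ldots, t_c)$. Let $B$ be the localization of
$A[\bs s, \bs t]$ at the maximal ideal $(\mf m_A, \bs s, \bs t)$. It
is a regular local ring of dimension $2(b+c)$. We are going to define
two quotients $X$ and $Y$ of $B$, both of them domains birational to
$A$.

Consider the subring
\[ C := A[z_1 / \nu, \ldots, z_b / \nu] \subset A[1/\nu] . \]
It is a quotient of $A[\bs s, \bs t]$, via $s_k \mapsto z_k / \nu$
and $t_l \mapsto 0$. Define $X := B \otimes_{A[\bs s, \bs t]} C$.

\begin{lem} \label{lem.X}
\begin{enumerate}
\item $X$ is a local domain of dimension $b + c$ containing $A$.
\item $I X \subset \bs s X$.
\item $(\bs s, \bs f)$ is a system of parameters of $X$, and
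$e(\bs s, \bs f; X) = E$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (2). Clearly $z_k = \nu s_k \in \bs s C$. Next,
$\sum_j x_{ij}^m y_{ij}^m \equiv q_i^m$ modulo $p$, and
$p \in \bs z A$. Hence $x_{i1}^m y_{i1}^m \in \bs z A$. Dividing by
$y_{i1}^m$, which is a factor of $\nu$, we get
$x_{i1}^m \in \bs s C$. So $I C \subset \bs s C$, and $C / \bs s C$
is a quotient of $A / I$.

The radical of $I$ is the prime ideal $\mf n := (\bs x, q_0)$. The
ring $A / \mf n$ is regular of dimension $c$, with regular parameters
$\bs y, \bs u$. Since $\nu \notin \mf n$ we have
$C \subset A_{\mf n}$. Let $\mf r := C \cap \mf n A_{\mf n}$. Then
\[ \bs s C \subset \mf r , \qquad C / \mf r = A / \mf n , \qquad
C_{\mf r} = A_{\mf n} . \]
In particular $\mf m_A C + \bs s C$ is a proper ideal, so it is a
maximal ideal of $C$, and $X$ is the localization of $C$ there. Also
$\mf r$ is the radical of $\bs s C$. It follows that
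$X / (\bs s, \bs f)$ has finite length, so $\dim X \leq b + c$. On
the other hand
$\dim X \geq \dim A_{\mf n} + \dim A / \mf n = b + c$. This proves
(1) and the first part of (3).

The elements $y_{i1}$ are units in $A_{\mf n}$. Hence the $x_{ij}$
with $j \geq 2$, together with $q_0, \ldots, q_n$, form a regular
system of parameters of $A_{\mf n}$. So $\bs s$ is a regular sequence
in $A_{\mf n}$, and
$\ell(A_{\mf n} / \bs s A_{\mf n}) = m^{n(N-1)}$. Now apply
(\ref{eq.euler}) to the sequence $\bs f$ and the complex
$K(\bs s) \otimes X$, whose homology is supported on the closure of
$\mf r$. By Theorem \ref{thm.koszul}(2) we obtain
\[ e(\bs s, \bs f; X) = m^{n(N-1)} \cdot e(\bs f; A / \mf n)
= m^{n(N-1)} \cdot m^{nN} d^{n+1} = E . \qedhere \]
\end{proof}

The second quotient is
\[ Y := B / (\bs s, \, f_1 - \omega t_1, \ldots, f_c - \omega t_c) .
\]

\begin{lem} \label{lem.Y}
The sequence defining $Y$ is regular, and $Y$ is a Cohen--Macaulay
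local domain of dimension $b + c$, with the same fraction field as
$A$.
\end{lem}

\begin{proof}
After adjoining $\omega$ to this sequence we get $b + c + 1$ elements
that generate the ideal $(\bs s, \bs f, \omega)$. The generators
$\bs s, \bs f, \omega$ are powers of distinct members of a regular
system of parameters of $B$. So the extended sequence is regular, in
any order. Hence $Y$ is Cohen--Macaulay of dimension $b + c$, and it
embeds in $Y[1/\omega]$. The latter ring is a nonzero localization of
\[ A[1/\omega][\bs t] / (f_1 - \omega t_1, \ldots, f_c - \omega t_c)
= A[1/\omega] . \qedhere \]
\end{proof}

\begin{prop} \label{prop.ideal}
The module $X \otimes_B Y$ has finite length, and:
\begin{enumerate}
\item $\chi^B(X, \mf b) = E$ for every nonzero ideal
$\mf b \subset Y$.
\item $\ell(X \otimes_B JY) < \epsilon E$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The $t_l$ are zero in $X$. So the regular sequence defining $Y$
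acts on $X$ as the sequence $(\bs s, \bs f)$. By Lemma
\ref{lem.X}(3) the module $X \otimes_B Y$ has finite length, and
$\chi^B(X, Y) = E$. If $\mf b \neq Y$ then
$\dim Y / \mf b < b + c$, and so $\chi^B(X, Y / \mf b) = 0$ by
Theorem \ref{thm.known}(1).

\medskip \noindent
(2) The module $T := X \otimes_B JY$ is annihilated by $\bs s$ and by
$\bs t$. By Lemma \ref{lem.X}(2) it is annihilated by $I$ as well.
Since $B / (\bs s, \bs t) = A$, the $A$-linear map
\[ J \to T , \quad a \mapsto 1 \otimes a \]
is surjective, and it vanishes on $IJ$. In $Y$ we have
$f_l = t_l \omega$ with $\omega \in J$, so
$1 \otimes f_l = t_l \otimes \omega = 0$. Therefore $T$ is a quotient
of the module $L$ of Proposition \ref{prop.estimate}.
\end{proof}

It remains to replace the ideal $JY$ by an integral domain.

\begin{lem} \label{lem.order}
Let $\mf b_1, \ldots, \mf b_{r-1}$ be nonzero ideals of $Y$. There is
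a finite $Y$-algebra $Y'$, which is a local domain with residue field
$\F_p$, such that
\[ Y' \cong Y \oplus \mf b_1 \oplus \cdots \oplus \mf b_{r-1} \]
as $Y$-modules.
\end{lem}

\begin{proof}
The polynomial $\theta^r - q_0$ is irreducible over the common
fraction field of $A$ and $Y$, by Eisenstein's criterion in
$A_{(q_0)}$. Hence $\widetilde{Y} := Y[\theta] / (\theta^r - q_0)$ is
a domain. It is local, with residue field $\F_p$. Choose a nonzero
element $a \in \bigcap_j \mf b_j$, and let
\[ Y' := Y \oplus a \mf b_1 \theta \oplus \cdots \oplus
a \mf b_{r-1} \theta^{r-1} \subset \widetilde{Y} . \]
This is a subring, because $a^2 Y \subset a \mf b_j$ for all $j$.
Since $\widetilde{Y}$ is integral over $Y'$, the ring $Y'$ is local,
with the same residue field.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm.main}}]
Carry out the construction with $\epsilon := 1 / \rho$. For a nonzero
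ideal $\mf b \subset Y$ consider the rational number
\[ \Delta(\mf b) := \ell(X \otimes_B \mf b) - E / \rho . \]
By Proposition \ref{prop.ideal}(2) we have $\Delta(JY) < 0$. The
length of $X \otimes_B \mf b$ is at least the minimal number of
generators of $\mf b$. Since $\dim Y \geq 2$, there is some
$k \geq 1$ such that $\Delta(\mf m_Y^k) > 0$. Hence we can find
positive integers $r_0, r_1, r_2$ with
\[ r_0 \, \Delta(Y) + r_1 \, \Delta(JY) + r_2 \, \Delta(\mf m_Y^k)
= 0 . \]
Put $r := r_0 + r_1 + r_2$. Lemma \ref{lem.order} provides a local
domain
\[ Y' \cong Y^{\oplus r_0} \oplus (JY)^{\oplus r_1} \oplus
(\mf m_Y^k)^{\oplus r_2} . \]
By the choice of the $r_i$, and by Proposition \ref{prop.ideal}(1),
\begin{equation} \label{eq.final}
\ell(X \otimes_B Y') = r E / \rho \quad \text{and} \quad
\chi^B(X, Y') = r E .
\end{equation}
The ring $Y'$ is not Cohen--Macaulay, since its summand $\mf m_Y^k$
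has depth $1$.

As a $B$-algebra, $Y'$ is generated by finitely many elements of its
maximal ideal. So $Y' = R / \mf q$, where $R$ is the localization of
a polynomial ring $B[v_1, \ldots, v_g]$ at $(\mf m_B, \bs v)$, and
$\mf q$ is a prime ideal. The ring $R \otimes_B X$ is a localization
of $X[\bs v]$, so it equals $R / \mf p$ for a prime ideal $\mf p$. We
have
\[ \dim R / \mf p + \dim R / \mf q = (b + c + g) + (b + c)
= \dim R . \]
Because $R$ is flat over $B$, there are isomorphisms
\[ \Tor^R_i(R / \mf p, R / \mf q) \cong \Tor^B_i(X, Y') . \]
Thus $\mf p$ and $\mf q$ meet properly. The rings $B$ and $R$ have
the same residue field, so (\ref{eq.final}) gives assertion (1). Both
$R / \mf p$ and $R / \mf q$ contain $A$, and this gives assertion
(2). Assertion (3) was noted above.
\end{proof}

\begin{rem}
Mixed characteristic is used in an essential way only in formula
(\ref{eq.key}). Each of the $n$ quadratic forms supplies one such
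relation, and each relation improves the bound on $\ell(L_0) / E$ by
a fixed factor. This is why $\rho$ can be made arbitrarily large
while $p$ stays fixed.
\end{rem}

\section{Reduction to the Diagonal over a Small Base}
\label{sec.diagonal}

The notation of the preceding sections is no longer in force. Here
$A$, $R$, $\mf p$ and $\mf q$ are as in Theorem \ref{thm.small}. In
particular $\hgt \mf p + \hgt \mf q = \dim R$.

Let $S$ be the localization of $R \otimes_A R$ at the preimage of
$\mf m_R$ under multiplication. The two local homomorphisms
$\pi_1, \pi_2 : R \to S$ are localizations of smooth ones. So they
are flat, and $S$ is regular. The kernel of the multiplication map
$S \to R$ is therefore generated by a regular sequence $\bs s$, of
length $n := \dim S - \dim R$. Define
\[ M := S / \pi_1(\mf p) S , \qquad N := S / \pi_2(\mf q) S . \]
Pulling back free resolutions of $R / \mf p$ and $R / \mf q$ along
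$\pi_1$ and $\pi_2$, we see that
\begin{equation} \label{eq.diagonal}
K(\bs s) \otimes_S \bigl( M \otimes^{\mathrm{L}}_S N \bigr) \cong
R / \mf p \otimes^{\mathrm{L}}_R R / \mf q
\end{equation}
in the derived category of $S$. Let $\Sigma$ be the set of primes
$\mf r$ in the support of $M \otimes_S N$ such that
$\dim S / \mf r = n$. By Theorem \ref{thm.koszul} these primes are
minimal in that support.

\begin{lem} \label{lem.generic}
For every $\mf r \in \Sigma$ one has
$\chi^{S_{\mf r}}(M_{\mf r}, N_{\mf r}) \leq
\ell(M_{\mf r} \otimes_{S_{\mf r}} N_{\mf r})$.
\end{lem}

\begin{proof}
Let $\mf r_i := \pi_i^{-1}(\mf r) \subset R$ for $i = 1, 2$, and let
$\mf r_0 \subset A$ be their common preimage. Then
$\mf p \subset \mf r_1$ and $\mf q \subset \mf r_2$. Put
\[ a_1 := \hgt \mf r_1 - \hgt \mf p , \qquad
a_2 := \hgt \mf r_2 - \hgt \mf q . \]
The local homomorphism $R_{\mf r_1} \to S_{\mf r}$ is flat. Its
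closed fiber is a localization of
\[ \kappa(\mf r_1) \otimes_{\kappa(\mf r_0)}
(R_{\mf r_2} / \mf r_0 R_{\mf r_2}) , \]
where $\kappa$ denotes the residue field, and it is faithfully flat
over $R_{\mf r_2} / \mf r_0 R_{\mf r_2}$. Hence
\[ \hgt \mf r \geq \hgt \mf r_1 + \hgt \mf r_2 - \hgt \mf r_0 . \]
But $\hgt \mf r = \dim R = \hgt \mf p + \hgt \mf q$. We conclude that
$a_1 + a_2 \leq \hgt \mf r_0 \leq 3$.

Suppose $a_1 = 0$. Then $S_{\mf r}$ is flat over the regular local
ring $R_{\mf p}$. So $M_{\mf r}$ is the quotient of $S_{\mf r}$ by a
regular sequence, and the inequality follows from Theorem
\ref{thm.koszul}(1). The case $a_2 = 0$ is symmetric.

Now suppose $a_1, a_2 \geq 1$. The domains $(R / \mf p)_{\mf r_1}$
and $(R / \mf q)_{\mf r_2}$ are not fields, so they have positive
depth. By flatness and the Auslander--Buchsbaum formula,
\[ \pd_{S_{\mf r}} M_{\mf r} + \pd_{S_{\mf r}} N_{\mf r}
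\leq (\hgt \mf r_1 - 1) + (\hgt \mf r_2 - 1)
\leq \dim S_{\mf r} + 1 . \]
According to Theorem \ref{thm.known}(2) we have
$\Tor_i^{S_{\mf r}}(M_{\mf r}, N_{\mf r}) = 0$ for $i \geq 2$, and
the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm.small}}]
We use in turn formulas (\ref{eq.diagonal}) and (\ref{eq.euler}),
Theorem \ref{thm.koszul}(2), Lemma \ref{lem.generic}, and Theorem
\ref{thm.koszul} again:
\begin{align*}
\chi^R(R / \mf p, R / \mf q)
& = \sum_i (-1)^i \, e \bigl( \bs s; \Tor^S_i(M,N) \bigr) \\
& = \sum_{\mf r \in \Sigma}
\chi^{S_{\mf r}}(M_{\mf r}, N_{\mf r}) \; e(\bs s; S / \mf r) \\
& \leq \sum_{\mf r \in \Sigma}
\ell(M_{\mf r} \otimes_{S_{\mf r}} N_{\mf r}) \;
e(\bs s; S / \mf r) \\
& = e(\bs s; M \otimes_S N)
\ \leq \ \ell \bigl( R / (\mf p + \mf q) \bigr) . \qedhere
\end{align*}
\end{proof}

\begin{rem}
There is a wide gap between the two theorems. The rings of Theorem
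\ref{thm.main} have very large dimension, and it grows with $\rho$.
We do not know the least dimension in which (\ref{eq.classical})
fails. Nor do we know whether the ratio of multiplicity to length can
be unbounded over a single regular local ring.
\end{rem}

\end{document}
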